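# Ergodicity of the Two-Dimensional Navier–Stokes Equations under Stationary Forces with Arbitrary Memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Navier–Stokes equations on the two-dimensional torus, at any viscosity, driven by a stationary random force that need not be Markovian, Gaussian or mixing. We assume that the force has a second moment and that its law is quasi-invariant under a dense family of rapidly decaying shifts in as few as four Fourier modes. We prove that solutions converge in law to a single statistical equilibrium and that their time averages converge almost surely, from every initial state. The stationary solution is ergodic, weakly mixing or mixing exactly when the force is. These facts follow from a zero–one law for asymptotic events (Theorem 2.1). The proof uses multiplicative ergodic theory, absolute continuity of stable manifolds, and a bracket argument that needs no roughness of the force.

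*Mathematics Subject Classification.* Primary 37H15, 35Q30; secondary 37D25, 60G10.
*Key words and phrases.* Non-Markovian forcing, quasi-invariant measure, stationary solution, Lyapunov exponents, Hopf argument.

## 1. Introduction. Forces with quasi-invariant law

In [H-M], Hairer and Mattingly proved that the two-dimensional Navier–Stokes equations have a unique statistical equilibrium when four suitable Fourier modes are driven by white noise. Kuksin, Nersesyan and Shirikyan [K-N-S] treated bounded degenerate forces that are independent on successive time intervals. In both cases the solution is a Markov process. The problem addressed here is whether the statistics remain independent of the initial state when the force is a general stationary process.

An ergodic theory for equations whose noise has memory was developed by Hairer [Ha] and by Hairer and Ohashi [H-O], with applications to ordinary differential equations driven by fractional Brownian motion. For partial differential equations, the closest results are those of Kuksin and Shirikyan [K-S.2] and Gao and Kuksin [G-K], surveyed in [Ku]. They give exponential mixing for bounded forces. They assume that the linearized equation is controllable, that the force has regular conditional densities, and that it forgets its past exponentially fast in total variation. The survey announces a version with algebraic forgetting, and calls the forgetting condition the most restrictive hypothesis. See also [L-X-Z] for a localized colored noise. Even for white noise mollified in time, uniqueness of the stationary measure is mentioned as unknown in [A-C-F, Section 7].

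These arguments lift the equation to a Markov process and exploit the randomness that remains when the past is known. Our main objective is to dispense with this. We assume nothing about the decay of correlations of the force, and we allow its past to determine its future. For example, the theorem applies to *any* stationary force with a second moment, once an arbitrarily small independent four-mode Gaussian force with covariance $e^{-t^2}$ is added to it. We obtain no rate of convergence, and our hypothesis excludes bounded forces. The theorem therefore complements the results above and does not contain them.

Let $H$ be the space of square integrable, divergence-free, mean-zero vector fields on $\mathbf R^2/(2\pi\mathbf Z)^2$, with norm $|\cdot|$. Let $V=H\cap H^1$, with norm $\|u\|=|\nabla u|$. Denote by $A$ the Stokes operator and by $B(u,v)$ the Leray projection of $u\cdot\nabla v$, and put $\tilde B(u,v)=B(u,v)+B(v,u)$. For $\nu>0$ consider
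$$\dot u+\nu Au+B(u,u)=f(t).\tag{1.1}$$

Fix a finite symmetric set $Z\subset\mathbf Z^2\setminus\{0\}$ that generates $\mathbf Z^2$ and contains two vectors of different lengths. Let $H_0$ be the span of the modes $j^\perp\cos(j\cdot x)$ and $j^\perp\sin(j\cdot x)$, $j\in Z$. For $Z=\{\pm(1,0),\pm(1,1)\}$ it has dimension four. Set
$$H_{l+1}=H_l+\operatorname{span}\{\tilde B(e,e'):e\in H_l,\ e'\in H_0\}.$$
Each $H_l$ is spanned by Fourier modes, and $\bigcup_lH_l$ is dense in $H$ ([H-M], Section 4).

Let $\mathcal D$ be the space of functions $g:\mathbf R\to H_0$ such that
$$\|g\|_a^2:=\int e^{2a|t|}|g(t)|^2\,dt<\infty\qquad\text{for all }a\ge0.$$

**Definition 1.1.** A *stationary force* is a random element $f$ of $L^2_{loc}(\mathbf R;H)$ whose law $\mathbf P$ is invariant under time shifts and satisfies $\mathbf E\int_0^1|f|^2dt<\infty$. Let $\mathcal H$ be the set of $h\in\mathcal D$ such that the law of $f+sh$ is equivalent to $\mathbf P$ for every real $s$. The force satisfies *condition* (Q) if $\mathcal H$ is dense in $\mathcal D$ for each of the norms $\|\cdot\|_a$.

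The set $\mathcal H$ is a translation invariant vector space. Section 4 verifies (Q) for several classes of forces.

We work on the Polish space $\Omega=L^2_{loc}(\mathbf R;H)\times C(\mathbf R;H)$ of pairs $x=(f,u)$, with shifts $\Theta_tx=x(t+\cdot)$ and metric
$$d(x,x')=\sum_{n\ge1}2^{-n}\min\Big\{1,\ \|f-f'\|_{L^2(-n,n)}+\sup_{[-n,n]}|u-u'|\Big\}.$$
A solution started at a finite time is extended to earlier times by its initial value. We write $u_\xi=u_\xi(f)$ for the solution with $u(0)=\xi$.

**Definition 1.2.** A Borel function $G$ on $\Omega$ is *asymptotic* if $G(x)=G(x')$ whenever $d(\Theta_tx,\Theta_tx')\to0$ as $t\to+\infty$.

We recall the multiplicative ergodic theorem in the form given by González-Tokman and Quas [G-Q], which builds on work of Ruelle [Ru] and of Lian and Lu [L-L].

**Theorem 1.1.** *Let $T_x$ be a strongly measurable cocycle of bounded operators on a separable Hilbert space $X$, over an invertible ergodic transformation $\Theta$ of a Lebesgue space, with $\log^+\|T_x\|$ integrable. Suppose that $T_x^n$ is within $e^{n\kappa}$ of a compact operator for all $n\ge1$, where $\kappa\ge-\infty$. Let $\lambda>\kappa$. Then there are $\lambda'<\lambda$ and, almost everywhere, a measurable splitting $X=E(x)\oplus F(x)$ into closed subspaces such that:*

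(i) *$E(x)$ has constant finite dimension, $T_xE(x)=E(\Theta x)$, and $T_xF(x)\subset F(\Theta x)$;*

(ii) *$\lim n^{-1}\log|T_x^nv|\ge\lambda$ for $0\ne v\in E(x)$, and $\limsup n^{-1}\log|T_x^nv|<\lambda'$ for $v\in F(x)$;*

(iii) *the projection $\pi_x$ onto $E(x)$ along $F(x)$ satisfies $n^{-1}\log^+\|\pi_{\Theta^nx}\|\to0$.*

## 2. The ergodic theorem

**Theorem 2.1.** *Let $\nu>0$, and let $f$ be a stationary force satisfying* (Q). *There is a probability measure $\mu$ on $\Omega$ that is invariant under all $\Theta_t$, has first marginal $\mathbf P$, is carried by solutions of* (1.1) *on $\mathbf R$, and has the following properties for every $\xi\in H$.*

(a) *(Zero–one law.) If $G$ is bounded and asymptotic, then $G(f,u)=G(f,u_\xi(f))$ for $\mu$-almost every $(f,u)$.*

(b) *(Convergence in law.) The law of $\Theta_t(f,u_\xi)$ converges weakly to $\mu$ as $t\to\infty$. In particular, the law of $u_\xi(t)$ has a limit that does not depend on $\xi$.*

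(c) *(Time averages.) Almost surely, the measures $T^{-1}\int_0^T\delta_{\Theta_t(f,u_\xi)}\,dt$ converge weakly. The limits for any two initial states agree almost surely. If the force is ergodic, the limit is $\mu$.*

(d) *(Inheritance.) For every $F\in L^2(\mu)$,*
$$\big(F-\mathbf E_\mu[F\mid f]\big)\circ\Theta_t\longrightarrow0\quad\text{weakly in }L^2(\mu)\text{ as }t\to\infty.$$
*Hence $\mu$ is ergodic, weakly mixing or mixing if and only if $\mathbf P$ is.*

Some hypothesis on the force is necessary, since a force that is constant in time may have several steady states.

*An outline of the proof of Theorem 2.1.*

- A shift $h\in\mathcal H$ decays so fast that it can be applied to a whole history of the fluid. We construct a stationary solution whose law is quasi-invariant under this action. This property replaces the Markov property. It implies that shifts placed in the distant future rarely change the value of a given measurable function (Lemmas 3.1–3.3).

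- We adjoin the future of the shift to the phase space. The linearization along the stationary solution then has stable spaces of finite codimension. Finite-dimensional families of shifts give discs, and we prove a lower bound for the stable holonomy between two nearby discs (Lemma 3.5). This is a form of Pesin's absolute continuity theorem; compare [P-S], [B-Y]. Discs generated by shifts of the noise are used in [L-L-L-Z] to prove the SRB property in the Markov case.

- The discs must be transversal to the stable spaces. The bracket arguments of [M-P] and [K-N-S] use irregularity of the force in time, which we do not have. We instead differentiate the failure of transversality along a shift close to a Dirac mass (Lemma 3.7). The required Lipschitz bound is related to Brin's estimate for invariant distributions (see [B-P]).

- Approximate controllability brings an arbitrary solution close to the stationary one, and a Hopf argument gives (a). Parts (b) and (d) follow because weak limits of shifted observables are asymptotic functions, an observation used by Coudène [Co].

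## 3. Proof of the ergodic theorem

We begin with standard facts ([Te], [K-S.1]). Equation (1.1) is well posed for initial data in $H$ and forces in $L^2_{loc}$. After the initial time, solutions belong to $C(V)\cap L^2_{loc}(D(A))$ and satisfy
$$\frac d{dt}|u|^2+\nu\|u\|^2\le\nu^{-1}|f|^2,\qquad\frac d{dt}\|u\|^2+\nu\|u\|^2\le\nu^{-1}|f|^2.\tag{3.1}$$

For $I=[s,t]$ put $[v]_I=\sup_I|v|+(\int_I\|v\|^2)^{1/2}$. Ladyzhenskaya's inequality gives $\|B(v,w)\|_{L^2(I;V')}\le C[v]_I[w]_I$. Let $v$ solve the linearized equation $\dot v+\nu Av+\tilde B(u,v)=g+g'$, or let $v$ be the difference between $u$ and a solution whose force differs by $g+g'$. Energy estimates give
$$[v]_I\le Ce^{C\int_I\|u\|^2}\big(|v(s)|+\|g\|_{L^1(I;H)}+\|g'\|_{L^2(I;V')}\big),\tag{3.2}$$
and, if $g'=0$,
$$|v(t)|\le e^{C\int_s^t\|u\|^2}|v(s)|+\int_s^te^{C\int_r^t\|u\|^2}|g(r)|\,dr.\tag{3.3}$$

By the implicit function theorem, the time-one map $\Phi:H\times L^2(0,1;H)\to H$ is smooth. For a suitable $C\ge1$, the number
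$$K(f,u)=C\exp C\Big(|u(0)|^2+\int_0^1|f|^2\Big)$$
bounds the first two derivatives of $\Phi$ on the unit ball about $(u(0),f)$. It also bounds the prefactor in (3.2) for $I=[0,1]$.

Let $J_{s,t}$ be the propagator of the linearized equation. It is compact on $H$ for $t>s$. If $u$ is a solution on $\mathbf R$ and $w\in V$, then $t\mapsto J_{s,t}w$ is continuous in $V$ for $t\ge s$. If $w$ is a trigonometric polynomial, Duhamel's formula applied to the constant function $w$ gives
$$\frac d{ds}J_{s,t}w=J_{s,t}\big(\nu Aw+\tilde B(u(s),w)\big).\tag{3.4}$$
In particular, $s\mapsto J_{s,t}$ is strongly continuous.

Put $R(f)=\sup_{T\ge0}(1+T)^{-1}\int_{-T}^T|f|^2$. For a stationary force this is almost surely finite, by Birkhoff's theorem. Let $\Omega_0$ be the set of pairs $(f,u)$ such that $R(f)<\infty$, $u$ solves (1.1) on $\mathbf R$, and $\liminf_{t\to-\infty}|u(t)|<\infty$.

For $R\ge1$, a pair has *size* $R$ if $R(f)\le R$ and one of the following holds:

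- the pair belongs to $\Omega_0$;
- $u$ is a solution started at a time $s\le0$, with $|u(s)|^2\le R$.

In the second case, for $g\in\mathcal D$, let $u^g$ be the solution with force $f+g$ and the same initial condition. The next lemma defines $u^g$ in the first case.

**Lemma 3.1.** *For $(f,u)\in\Omega_0$ and $g\in\mathcal D$, there is a unique solution $u^g$ on $\mathbf R$ with force $f+g$ such that $u^g-u$ decays faster than every exponential at $-\infty$. The maps $S_g(f,u)=(f+g,u^g)$ form a Borel action of $\mathcal D$ on $\Omega_0$. Moreover, there are $a=a(R)\ge1$ and $C=C(R,b)$ such that, for all pairs of size $R$ and all $\|g\|_0,\|g'\|_0\le b$,*
$$|u^g(t)-u^{g'}(t)|\le Ce^{a|t|}\int_{-\infty}^te^{a|r|}|g(r)-g'(r)|\,dr.\tag{3.5}$$

*Proof.* For a pair in $\Omega_0$, suppose first that $g$ and $g'$ vanish near $-\infty$, and let $u^g$ and $u^{g'}$ equal $u$ there. For both kinds of pairs, (3.1) gives, on the domain of the solution,
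$$|u^g(t)|^2\le CR(1+|t|)+Cb^2,\qquad\int_r^t\|u^g\|^2\le CR(1+|r|+|t|)+Cb^2,$$
with $C=C(\nu)$. Thus (3.3) implies (3.5).

For general $g$, (3.5) shows that the solutions corresponding to $g1_{[-N,\infty)}$ converge locally uniformly as $N\to\infty$. Their limit $u^g$ is a solution. It depends measurably on the data and satisfies the same bounds. Taking $g'=0$ in (3.5) gives the decay at $-\infty$. Uniqueness follows from (3.3) with $s\to-\infty$, and it implies $S_{g+g'}=S_gS_{g'}$. □

Fix a countable set $\mathcal H_*\subset\mathcal H$ that is dense in $\mathcal D$ for every $\|\cdot\|_a$ and invariant under integer translations.

**Definition 3.1.** A probability measure $\mu$ on $\Omega_0$ is *admissible* if it is $\Theta_1$-invariant, $\log K\in L^1(\mu)$, and $(S_h)_*\mu$ is equivalent to $\mu$ for every $h$ in the real span of $\mathcal H_*$.

**Lemma 3.2.** (i) *There is an admissible measure that has first marginal $\mathbf P$ and is invariant under all $\Theta_t$.*

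(ii) *Almost every $\Theta_1$-ergodic component of an admissible measure is admissible.*

*Proof.* (i) Let $w_t(f)$ be the solution started from $0$ at time $-t$. Let $\mu_T$ be the average of the laws of $(f,w_t(f))$ over $0\le t\le T$. By (3.1), $\mathbf E\|w_t(r)\|^2$ is bounded uniformly in $t$ and $r$. For $t\ge N$, the restriction of $w_t$ to $[-N,N]$ is a continuous function of $(w_t(-N),f)$. Hence $\mu_T$ converges weakly along some sequence $T\to\infty$.

The limit $\mu$ is invariant under all shifts, has first marginal $\mathbf P$, and is carried by solutions on $\mathbf R$. It satisfies $\int|u(0)|^2d\mu<\infty$. Therefore $\log K\in L^1(\mu)$ and, by Poincaré recurrence, $\mu(\Omega_0)=1$.

Let $h\in\mathcal H$, and let $\rho$ be the density of the law of $f+h$ with respect to $\mathbf P$. Define a continuous map $S_h^N:\Omega\to\Omega$ as follows: add $h$ to the force, keep $u$ up to time $-N$, and solve the equation with force $f+h$ afterwards. By (3.5), for almost every $f$,
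$$\sup_{t\ge N}d\big(S_h^N(f,w_t(f)),\,(f+h,w_t(f+h))\big)\to0\qquad(N\to\infty).$$
For Lipschitz $F:\Omega\to[0,1]$ and $L>0$,
$$\mathbf EF(f+h,w_t(f+h))=\mathbf E\,\rho F(f,w_t(f))\le L\,\mathbf EF(f,w_t(f))+\mathbf E\,\rho1_{\rho>L}.$$
Average in $t$, let $T\to\infty$, and then let $N\to\infty$. Since $S_h^N\to S_h$ on $\Omega_0$, we obtain
$$\int F\circ S_h\,d\mu\le L\int F\,d\mu+\mathbf E\,\rho1_{\rho>L}.$$
This extends to Borel $F:\Omega\to[0,1]$ by approximation in $L^1(\mu+(S_h)_*\mu)$. Hence $(S_h)_*\mu\ll\mu$. Applying this to $-h$ gives equivalence.

(ii) The ergodic component of $x$ is $\mu_x=\lim n^{-1}\sum_{i<n}\delta_{\Theta_{-i}x}$. Since $d(\Theta_{-i}S_hx,\Theta_{-i}x)\to0$, the map $S_h$ preserves the fibres of $x\mapsto\mu_x$. If $(S_h)_*\mu=\rho\mu$ with $\rho>0$, uniqueness of disintegration gives $(S_h)_*\mu_x=\rho\mu_x$ for almost every $x$.

By Fubini's theorem, for almost every $x$ and every $h\in\mathcal H_*$, the set $\{s:(S_{sh})_*\mu_x\sim\mu_x\}$ has full Lebesgue measure. It is a subgroup of $\mathbf R$, so it equals $\mathbf R$. The integrability condition also passes to almost every component. □

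We denote Lebesgue measure on $\mathbf R^k$ by $m$, and the closed ball of radius $r$ about $0$ by $B_r$. For $k=0$, $m$ is the unit mass. Given $h_1,\dots,h_k$ and $p\in\mathbf R^k$, we write $h_p=\sum p_ih_i$. We also write $h^n=h(\cdot-n)$, so that $\Theta_nS_{h^n}=S_h\Theta_n$.

**Lemma 3.3.** *Let $\mu$ be admissible.*

(i) *Let $\Gamma\subset\Omega_0$ be Borel and $h_1,\dots,h_k\in\mathcal H_*$. For almost every $x\in\Gamma$, we have $m\{p\in B_r:S_{h_p}x\in\Gamma\}>0$ for all $r>0$.*

(ii) *If $G$ is bounded and Borel and $h\in\operatorname{span}\mathcal H_*$, then $G\circ S_{h^n}\to G$ in $L^1(\mu)$ as $n\to+\infty$.*

*Proof.* (i) Let $\Gamma'\subset\Gamma$ be the set where the assertion fails. For each $x$, the set $\{p:S_{h_p}x\in\Gamma'\}$ consists of points of $\{p:S_{h_p}x\in\Gamma\}$ at which the latter set is locally null. Hence it is null. By Fubini's theorem, $\mu(S_{h_p}^{-1}\Gamma')=0$ for some $p$, and so $\mu(\Gamma')=0$.

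(ii) By (3.5), $S_{h^n}x\to x$ for every $x\in\Omega_0$. This proves the assertion for continuous $G$. If $(S_h)_*\mu=\rho\mu$, then $(S_{h^n})_*\mu$ has density $\rho\circ\Theta_n$. These densities are uniformly integrable, so the general case follows by approximation. □

The next lemma is a version of the controllability theorem of Agrachev and Sarychev [A-S]. Since our force depends on time, we include a proof, using the scaling method of [G-H-M].

**Lemma 3.4.** *Let $u$ solve* (1.1) *on $[-1,0]$, and let $\xi\in H$ and $\delta>0$. There is $c\in L^2(-1,0;H_0)$ such that the solution $w$ with force $f+c$ and $w(-1)=\xi$ satisfies $|w(0)-u(0)|<\delta$.*

*Proof.* Call $g\in H$ *reachable* if every state $\xi$, at every starting time, can be steered arbitrarily close to $\xi+g$ in arbitrarily short time by an $H_0$-valued control. Sums and limits of reachable vectors are reachable.

Let $e$ and $g$ be trigonometric polynomials. Let $w$ have force $f+g/\tau$ and initial value $w(s)=\xi+\tau^{-1/2}e$. Then
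$$w(s+\tau)-\tau^{-1/2}e\to\xi+g-B(e,e)\qquad(\tau\to0),\tag{3.6}$$
locally uniformly in $s$. Indeed, for smooth $\xi'$, the function
$$U(t)=\tau^{-1/2}e+\xi'+\tau^{-1}(t-s)(g-B(e,e))$$
solves (1.1) on $[s,s+\tau]$ with force $g/\tau+O(\tau^{-1/2})$, and $\int_s^{s+\tau}\|U\|^2\to\|e\|^2$. So (3.3) gives $|w-U|(s+\tau)\le C(e)|\xi-\xi'|+o(1)$, which proves (3.6).

Taking $e=0$ shows that $H_0$ is reachable. Suppose that $H_l$ is reachable and $e\in H_l$. Move by approximately $\tau^{-1/2}e$, wait for time $\tau$, and move back. By (3.6) and continuity in the initial state, $-B(e,e)$ is reachable. For multiples $e_1\in H_l$ and $e_2\in H_0$ of single modes, $B(e_1\pm e_2,e_1\pm e_2)=\pm\tilde B(e_1,e_2)$. Thus $H_{l+1}$ is reachable, and by induction so is $H$.

Now steer $\xi$ close to $u(-1)$ in a short time, switch off the control, and apply (3.3). □

We next prove the holonomy estimate in an abstract setting. Let $X$ be a separable Hilbert space, let $\varphi_n:X\to X$, $n\ge0$, be $C^2$ maps, and put $\varphi^n=\varphi_{n-1}\circ\dots\circ\varphi_0$. Fix $k\ge0$, $\beta\in(0,1]$, $\varepsilon=\beta/10$ and $\ell\ge1$.

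**Definition 3.2.** Let $z\in X$, $z_n=\varphi^n(z)$ and $T_n=D\varphi_n(z_n)$. The point $z$ is *$\ell$-regular* if there are splittings $X=E_n\oplus F_n$, with $\dim E_n=k$ and projections $\pi_n$ onto $E_n$, and norms $|\cdot|_n$, such that:

(R1) $T_nE_n=E_{n+1}$ and $T_nF_n\subset F_{n+1}$;

(R2) $|T_nv|_{n+1}\ge e^{-\varepsilon}|v|_n$ on $E_n$, and $|T_nv|_{n+1}\le e^{-2\beta}|v|_n$ on $F_n$;

(R3) $|v|_n=\max\{|\pi_nv|_n,|v-\pi_nv|_n\}$ and $\frac12|v|\le|v|_n\le\ell e^{\varepsilon n}|v|$;

(R4) $\|D^2\varphi_n\|\le\ell e^{\varepsilon n}$ on the unit ball about $z_n$.

Zero Lyapunov exponents are allowed, and they are included in $E_n$.

**Lemma 3.5.** *There are $\delta,c>0$, depending only on $k,\beta,\ell$, with the following property. Let $\Lambda:\mathbf R^k\to X$ be linear with $\|\Lambda\|\le\ell$. Let $\gamma,\gamma':B_2\to X$ be such that $\gamma-\Lambda$ and $\gamma'-\Lambda$ are $\delta$-Lipschitz and $\sup|\gamma-\gamma'|\le\delta$. Let $P\subset B_1$ be compact. Suppose that for each $p\in P$ the point $\gamma(p)$ is $\ell$-regular, with $|\pi_0\Lambda\alpha|\ge|\alpha|/\ell$ for all $\alpha\in\mathbf R^k$. Then the set*
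$$P'=\{q\in B_2:\text{ for some }p\in P,\ |\varphi^j\gamma'(q)-\varphi^j\gamma(p)|\le e^{-\beta j}\text{ for all }j\ge0\}$$
*satisfies $m(P')\ge c\,m(P)$.*

*Proof.* Constants depend only on $k,\beta,\ell$. We choose $\rho<1/2$ small, then $\delta$ small, and then take $n$ large. Put $r_n=e^{-3\beta n/2}$.

Fix $p\in P$, $z=\gamma(p)$ and $\sigma\in\{\gamma,\gamma'\}$. Define
$$v_j(\alpha)=\varphi^j\sigma(p+\alpha)-z_j,\qquad Y(\alpha)=\pi_nv_n(\alpha),$$
$$D^\sigma(\rho)=\{\alpha:|\alpha|\le\rho,\ |v_j(\alpha)|\le\rho e^{-\beta j}\text{ for }0\le j\le n\}.$$
We claim that:

1. $Y$ is injective on $D^\sigma(2\rho)$, and $Y(D^\sigma(\rho))$ contains $\{y\in E_n:|y|\le r_n\}$;
2. $|v_n-Y|\le r_n$ on $D^\sigma(2\rho)$;
3. $C^{-1}\mathcal J\le|\det DY|\le C\mathcal J$ almost everywhere on $D^\sigma(2\rho)$, where $\mathcal J=|\det(T_{n-1}\cdots T_0\pi_0\Lambda)|$.

The equation $Y(\alpha)=y$ is the boundary value problem
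$$v_0=\Lambda\alpha+\eta(\alpha),\qquad v_{j+1}=T_jv_j+N_j(v_j)\quad(j<n),\qquad\pi_nv_n=y.\tag{3.7}$$
Here $\eta$ is $\delta$-Lipschitz, $|\eta(0)|\le\delta$, and $N_j(0)=0$. By (R3) and (R4),
$$|DN_j(v)w|_{j+1}\le C\rho e^{-(\beta-2\varepsilon)j}|w|\qquad\text{if }|v|\le2\rho e^{-\beta j}.\tag{3.8}$$

First regard $\eta$ and $N_j$ as given vectors. Solve (3.7) for the $E_j$-components backwards in time, then for $\alpha$ by inverting $\pi_0\Lambda$, and then for the $F_j$-components forwards in time. By (R2), the unique solution satisfies
$$\|(\alpha,v)\|:=\max\Big\{|\alpha|,\max_{j\le n}e^{\beta j}|v_j|\Big\}\le C\Big(e^{\beta n}|y|_n+|\eta|+\max_{j<n}e^{\beta j}|N_j|_{j+1}\Big).$$
Thus (3.7) is a fixed point problem for a map with Lipschitz constant $C(\rho+\delta)\le1/2$ on the ball $\|(\alpha,v)\|\le2\rho$. If $|y|\le r_n$, this map sends $0$ to a point of norm at most $C(\delta+e^{(\beta+\varepsilon)n}r_n)\le\rho/2$. This proves claim 1.

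On $D^\sigma(2\rho)$, the forward equation and (3.8) give
$$|v_n-Y|\le Ce^{-2\beta n}+C\sum_{j<n}e^{-2\beta(n-j)}e^{-(2\beta-2\varepsilon)j}\le r_n,$$
which is claim 2.

For claim 3, let $\alpha\in D^\sigma(2\rho)$ be such that $\sigma$ is differentiable at $p+\alpha$. Almost every $\alpha$ has this property, by Rademacher's theorem. Put $V_j=Dv_j(\alpha)$ and $U_j=\pi_jV_j$. Then
$$V_0=\Lambda+O(\delta),\qquad V_{j+1}=(T_j+DN_j)V_j.$$
The range of $V_0$ lies in a cone $\{|w|_0\le L|\pi_0w|_0\}$, with $L=L(\ell)\ge1$. By (R2) and (3.8), the cones $\{|w|_j\le L|\pi_jw|_j\}$ are forward invariant when $\rho$ is small. It follows inductively that $U_j$ is invertible and that $U_{j+1}=T_j(I+M_j)U_j$, where
$$M_j=(T_j|_{E_j})^{-1}\pi_{j+1}DN_j\,V_jU_j^{-1}$$
is an endomorphism of $E_j$ with $|\cdot|_j$-norm at most $C\rho e^{-(\beta-2\varepsilon)j}$. The products $\prod_j\det(I+M_j)$ are therefore bounded above and away from zero. Since $U_0=\pi_0\Lambda(I+O(\delta))$, claim 3 follows.

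Now define
$$\Pi'(p)=p+\{\alpha\in D^{\gamma'}(\rho):|Y(\alpha)|\le r_n\},\qquad\Pi(p)=p+\{\alpha\in D^\gamma(2\rho):|Y(\alpha)|\le5r_n\}.$$
Claims 1 and 3 and the area formula give $m(\Pi'(p))>0$ and $m(\Pi(p))\le C\,m(\Pi'(p))$.

Suppose that $\Pi'(p)$ meets $\Pi'(\tilde p)$. By the triangle inequality, $\tilde p-p$ belongs to the set $D^\gamma(2\rho)$ associated with $p$. By claim 2, $|\varphi^n\gamma(\tilde p)-\varphi^n\gamma(p)|\le4r_n$. A second use of claim 2 gives $\tilde p\in\Pi(p)$.

Choose a maximal disjoint family $\{\Pi'(p_i)\}$. It is countable, and the sets $\Pi(p_i)$ cover $P$. Hence
$$m(P)\le C\sum_im(\Pi'(p_i))\le C\,m(P_n'),$$
where $P_n'$ is defined like $P'$ but with $j\le n$. Since $P$ is compact, the sets $P_n'$ are compact and decrease to $P'$. Let $n\to\infty$. □

We return to (1.1). For the next two lemmas, $\mu$ is admissible and $\Theta_1$-ergodic. Put
$$X=H\times\mathcal Y,\qquad\mathcal Y=L^2([0,\infty),e^{2t}dt;H_0).$$
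For $x=(f,u)\in\Omega_0$ define
$$\varphi_x(\xi,g)=\big(\Phi(\xi,f+g),\,g(1+\cdot)\big),\qquad T_x=D\varphi_x(u(0),0).$$
Thus
$$T_x(\xi,g)=\Big(J_{0,1}\xi+\int_0^1J_{r,1}g(r)\,dr,\ g(1+\cdot)\Big).$$
The first component of $T_x^n$ is a compact operator, and the second has norm at most $e^{-n}$. We apply Theorem 1.1 with $\kappa=-1$ and $\lambda=0$. Let $E(x)\oplus F(x)$ be the resulting splitting, put $k=\dim E(x)$, and choose $\beta\in(0,1]$ with $\lambda'\le-2\beta$.

**Lemma 3.6.** *There are Borel sets $\Gamma_\ell$, increasing to a set of full measure, with the following property. If $x=(f,u)\in\Gamma_\ell$, then $R(f)\le\ell$, $K(\Theta_nx)\le\ell e^{\varepsilon n}$ for $n\ge0$, and $(u(0),0)$ is $\ell$-regular for the maps $\varphi_{\Theta_nx}$, with the splittings $E(\Theta_nx)\oplus F(\Theta_nx)$.*

*Proof.* This is the usual construction of Lyapunov norms. The exponents on $E$ are finite, so $\log|\det T_x|_E|$ is integrable, and hence so is $\log^+\|(T_x|_E)^{-1}\|$. By the two-sided Oseledets theorem on $E$ and the uniform boundedness principle on $F$, the functions
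$$c_E(x)=\sup_{n\ge0}e^{-\varepsilon n}\|T_x^{-n}|_E\|,\qquad c_F(x)=\sup_{n\ge0}e^{2\beta n}\|T_x^n|_F\|$$
are finite almost everywhere. We put $c_E=1$ if $k=0$.

The functions $\log c_E\circ\Theta_1-\log c_E$ and $\log c_F-\log c_F\circ\Theta_1$ are bounded above by integrable functions. Therefore $c_E$ and $c_F$ grow subexponentially along almost every orbit. So do $K$ and $\|\pi_x\|$. The norms
$$|v|_x=\max\Big\{\sup_{n\ge0}e^{-\varepsilon n}|T_x^{-n}\pi_xv|,\ \sup_{n\ge0}e^{2\beta n}|T_x^n(v-\pi_xv)|\Big\}$$
satisfy (R2) and $\frac12|v|\le|v|_x\le(c_E+c_F)(1+\|\pi_x\|)|v|$. All the required bounds thus hold with a finite measurable $\ell(x)$. □

The following transversality lemma uses no regularity or irregularity of the force.

**Lemma 3.7.** *For almost every $x$, we have $\pi_x(\{0\}\times\mathcal Y)=E(x)$.*

*Proof.* Let $W(x)$ be the finite-dimensional space of functionals $\Psi\in X^*$ that vanish on $F(x)$ and on $\{0\}\times\mathcal Y$. We must show that $W(x)=0$.

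For $\Psi\in W(x)$ put $\Psi_n=\Psi\circ(T_x^n|_E)^{-1}\pi_{\Theta_nx}$, so that $\Psi_{n+1}\circ T_{\Theta_nx}=\Psi_n$. Define $\psi(n)\in H$ by $\Psi_n(\xi,0)=\langle\psi(n),\xi\rangle$, and put $\psi(t)=J_{t,n}^*\psi(n)$ for $0\le t\le n$. These definitions are consistent, and $\psi$ is weakly continuous. On $\Gamma_\ell$, (R2) and (R3) give
$$|\psi(n)|\le2\ell e^n\|\Psi\|.\tag{3.9}$$
For compactly supported $g$ we have $0=\Psi(0,g)=\int\langle\psi(t),g(t)\rangle\,dt$. Hence the following statement holds for $l=0$:

$(\mathrm I_l)$ For almost every $x$, all $\Psi\in W(x)$ and all $t\ge0$, we have $\psi(t)\perp H_l$.

If $(\mathrm I_l)$ holds for all $l$, then $\psi(0)=0$, so $\Psi=0$. We assume $(\mathrm I_l)$ and prove $(\mathrm I_{l+1})$.

*Step 1: nearby trajectories.* Let $L_n(x):X^*\to H$ be the orthogonal projection onto $W(x)$ followed by the map $\Psi\mapsto\psi(n)$. These operators have finite rank and depend measurably on $x$. By Lusin's theorem, it suffices to consider a compact set $\Gamma\subset\Gamma_\ell$ on which the conclusion of $(\mathrm I_l)$ holds and every $L_n$ is norm continuous.

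Let $x\in\Gamma$ satisfy Lemma 3.3(i) for every single $h\in\mathcal H_*$. Assume also that Theorem 1.1, applied to the compact cocycle $J$ with any integer $\lambda$, holds along the orbit of $x$. Almost every $x\in\Gamma$ has both properties.

Fix $\Psi\in W(x)$, $e\in H_l$, $e'\in H_0$, $t_0>0$ and an integer $N>t_0+1$. The constants below do not depend on $i$ or $n$. Let $a=a(\ell)$ be as in Lemma 3.1. Choose $h_i\in\mathcal H_*$ with
$$\|h_i-i\,1_{[t_0,t_0+1/i]}\,e'\|_{a+1}\le1/i.$$
Then choose $s_i\ne0$ such that $|s_i|(1+\|h_i\|_0)\le1/i$ and
$$x_i=(f_i,u_i):=S_{s_ih_i}x\in\Gamma.$$
Put $v_i=(u_i-u)/s_i$. By (3.5), we have $x_i\to x$, $v_i(0)\to0$ and $|v_i(n)|\le Ce^{an}$. By (3.2), $[v_i]_{[n,n+1]}\le Ce^{(a+\varepsilon)n}$.

Let $J^i$ be the propagator along $u_i$. The difference $(J^i-J)\xi$ solves the equation linearized about $u_i$, with source $-s_i\tilde B(v_i,J\xi)$. So (3.2) gives
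$$\|J^i_{n,n+1}-J_{n,n+1}\|\le C|s_i|e^{(a+1)n},\qquad\sup_{0\le t\le N}\|J^i_{t,N}-J_{t,N}\|\le C|s_i|.\tag{3.10}$$

The function $v_i$ solves the equation linearized about $u$, with source $h_i-s_iB(v_i,v_i)$. Therefore, for $t\ne t_0$,
$$v_i(t)\to v(t):=1_{t>t_0}\,J_{t_0,t}e'.$$
Since $v_i$ is bounded in $L^2(0,N;V)$, it also converges weakly in that space.

Let $\psi^i$ correspond to the orthogonal projection of $\Psi$ onto $W(x_i)$. Then $\psi^i(N)\to\psi(N)$. By (3.10), $\psi^i\to\psi$ in $H$, uniformly on $[0,N]$.

*Step 2: a Lipschitz bound modulo a finite-dimensional space.* Theorem 1.1 for $J$ and the uniform boundedness principle give a closed subspace $F'\subset H$ of finite codimension such that
$$\|J_{N,n}|_{F'}\|\le Ce^{-(a+3)n}\qquad(n\ge N).$$
For $\xi\in F'$, (3.9) shows that $\langle\psi^i(n),J_{N,n}\xi\rangle\to0$ as $n\to\infty$. Telescoping, and using (3.9) and (3.10), we get
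$$|\langle\psi^i(N),\xi\rangle|=\Big|\sum_{n\ge N}\big\langle\psi^i(n+1),(J^i_{n,n+1}-J_{n,n+1})J_{N,n}\xi\big\rangle\Big|\le C|s_i|\,|\xi|.$$
Let $\zeta_i$ be the orthogonal projection of $\psi^i(N)$ onto the finite-dimensional space $(F')^\perp$. By the last bound and (3.10),
$$\psi^i(t)=J_{t,N}^*\zeta_i+s_ib_i(t),\qquad\sup_i\sup_{0\le t\le N}|b_i(t)|<\infty.\tag{3.11}$$

For a trigonometric polynomial $w$, (3.4) gives
$$\frac d{dt}\langle b_i,w\rangle=\langle b_i,\nu Aw+\tilde B(u,w)\rangle+\langle\psi^i,\tilde B(v_i,w)\rangle,$$
which is bounded in $L^2(0,N)$. So the functions $b_i$ are bounded and weakly equicontinuous. Since
$$y(t):=\nu Ae+\tilde B(u(t),e)$$
is continuous in $H$, the functions $\langle b_i(t),y(t)\rangle$ form a precompact subset of $C[0,N]$.

*Step 3: the bracket.* By $(\mathrm I_l)$ at $x_i$, we have $\langle\psi^i(t),e\rangle\equiv0$. Differentiating with (3.4) gives $\langle\psi^i,y+s_i\tilde B(v_i,e)\rangle=0$. In view of (3.11), this says that
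$$-\langle\psi^i(t),\tilde B(v_i(t),e)\rangle=\langle\zeta_i/s_i,J_{t,N}y(t)\rangle+\langle b_i(t),y(t)\rangle.$$
The left side converges weakly in $L^2(0,N)$ to $-\langle\psi,\tilde B(v,e)\rangle$. The last term converges uniformly along a subsequence. The first term on the right lies in a fixed finite-dimensional space of continuous functions, which is weakly closed.

It follows that $\langle\psi(t),\tilde B(v(t),e)\rangle$ agrees almost everywhere with a continuous function. But it vanishes for $t<t_0$, and it tends to $\langle\psi(t_0),\tilde B(e',e)\rangle$ as $t\downarrow t_0$. Hence
$$\langle\psi(t_0),\tilde B(e',e)\rangle=0.$$
This holds for every $t_0>0$, and by continuity for $t_0=0$. Thus $(\mathrm I_{l+1})$ holds. □

*Proof of Theorem 2.1.* Take $\mu$ from Lemma 3.2(i). We prove (a) for every admissible measure, and then deduce the other assertions.

*Proof of* (a). By Lemma 3.2(ii), we may assume for this part that $\mu$ is $\Theta_1$-ergodic. By passing to level sets, we may assume that $G$ takes only the values $0$ and $1$. Put
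$$G'(f,u)=G(f,u_\xi(f)),\qquad\Delta=\{G\ne G'\}.$$
We must show that $\mu(\Delta)=0$.

Let $g_1,\dots,g_k$ range over a countable dense subset of $\mathcal Y$ consisting of functions with compact support in $(0,\infty)$, and put $\Lambda\alpha=(0,\sum\alpha_ig_i)$. By Lemma 3.7, countably many sets of the form
$$\{x\in\Gamma_\ell:\ \|\Lambda\|\le\ell,\ |\pi_x\Lambda\alpha|\ge|\alpha|/\ell\text{ for all }\alpha\}$$
cover almost every point. Let $\Gamma$ be a compact subset of one of them. Let $R\ge\max\{\ell,|\xi|^2\}$, and let $\mathcal K=\{w:\|w\|\le R\}$, which is compact in $H$. For $n\ge2$ put
$$A_n=\{x:\Theta_nx\in\Gamma,\ u_\xi(n-1)\in\mathcal K\}.$$
It suffices to prove that
$$\mu(\Delta\cap A_n)\to0.\tag{3.12}$$
Indeed, finitely many sets $\Gamma$ cover all but an arbitrarily small part of the space. Also, (3.1) shows that $\mu\{u_\xi(n-1)\notin\mathcal K\}$ is small for large $R$, uniformly in $n\ge2$.

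Let $\delta$ and $c$ be given by Lemma 3.5. By Lemma 3.4, continuity and the compactness of $\Gamma\times\mathcal K$, there are finitely many controls $c_j\in L^2(-1,0;H_0)$ with the following property. For every $(\hat f,\hat u)\in\Gamma$ and every state in $\mathcal K$, one of the forces $\hat f+c_j$ steers that state from time $-1$ to within $\delta/2$ of $\hat u(0)$ at time $0$.

Extend $c_j$ and $g_i$ by zero, and let $a=a(R)$. Choose $h_i,\tilde h_j\in\mathcal H_*$ with
$$\|h_i-g_i\|_{a+1}\le\eta,\qquad\|\tilde h_j-c_j\|_{a+1}\le\eta,$$
where $\eta\le1$ will be fixed below. The norms $\|\cdot\|_0$ of $c_j$, $h_p$ and $\tilde h_j+h_p$, for $p\in B_2$, are bounded independently of $\eta$.

For $x\in A_n$ write $\hat x=\Theta_nx=(\hat f,\hat u)$ and $w=u_\xi(n+\cdot)$. Both $(\hat f,\hat u)$ and $(\hat f,w)$ have size $R$. Pick $j$ with $|w^{c_j}(0)-\hat u(0)|<\delta/2$, and define maps $B_2\to X$ by
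$$\gamma(p)=\big(\hat u^{h_p}(0),\,h_p|_{[0,\infty)}\big),\qquad\gamma'(q)=\big(w^{\tilde h_j+h_q}(0),\,(\tilde h_j+h_q)|_{[0,\infty)}\big).$$
The $g_i$ vanish for negative times and the $c_j$ vanish for positive times. So (3.5) shows that $\gamma-\Lambda$ and $\gamma'-\Lambda$ are $C\eta$-Lipschitz, and that $\sup|\gamma-\gamma'|\le\delta/2+C\eta$. Here $C$ does not depend on $x$, $n$ or $\eta$. Fix $\eta$ so that $C\eta\le\delta/2$.

Put $P(\hat x)=\{p\in B_1:S_{h_p}\hat x\in\Gamma\}$. By Lemma 3.3(i),
$$m(P(\hat x))>0\qquad\text{for almost every }\hat x\in\Gamma.\tag{3.13}$$
The maps $\varphi_{\Theta_r\hat x}$ and $\varphi_{\Theta_rS_{h_p}\hat x}$, $r\ge0$, differ only by translations in $\mathcal Y$. These translations carry the orbit of $\gamma(p)$ to the orbit of $(\hat u^{h_p}(0),0)$. Thus, for $p\in P(\hat x)$, the point $\gamma(p)$ is $\ell$-regular for the maps $\varphi_{\Theta_r\hat x}$, and Lemma 3.5 applies to every compact $P\subset P(\hat x)$.

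Let $q\in P'$ correspond to $p\in P$. At each integer time $r\ge0$, the solutions $\hat u^{h_p}$ and $w^{\tilde h_j+h_q}$ are within $e^{-\beta r}$ of each other, and so are their forces in $L^2(r,r+1)$. By (3.2) and Lemma 3.6, the solutions are within $2\ell e^{(\varepsilon-\beta)r}$ of each other on $[r,r+1]$. Since $G$ is asymptotic,
$$G\big(S_{h_p^n}x\big)=G'\big(S_{(\tilde h_j+h_q)^n}x\big).\tag{3.14}$$

For any $x\in\Omega_0$, let $Z_n(x)$ be the set of $p\in B_2$ such that
$$G\big(S_{h_p^n}x\big)\ne G(x),\qquad\text{or}\qquad G'\big(S_{(\tilde h_j+h_p)^n}x\big)\ne G'(x)\text{ for some }j.$$
By Lemma 3.3(ii) and dominated convergence,
$$\int m(Z_n(x))\,d\mu(x)\to0.\tag{3.15}$$

If $x\in\Delta\cap A_n$ and $P\subset P(\hat x)\setminus Z_n(x)$ is compact, then (3.14) forces $P'\subset Z_n(x)$. Lemma 3.5 and inner regularity give
$$m(Z_n(x))\ge c\big(m(P(\Theta_nx))-m(Z_n(x))\big).$$
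Hence, for every $\theta>0$,
$$\mu(\Delta\cap A_n)\le\mu\{\hat x\in\Gamma:m(P(\hat x))\le\theta\}+\mu\Big\{m(Z_n)>\frac{c\theta}{1+c}\Big\}.$$
Let $n\to\infty$ and then $\theta\to0$. By (3.15) and (3.13), we obtain (3.12). This proves (a).

*Proof of* (b) *and* (d). Let $F$ be bounded and Lipschitz on $\Omega$. We claim that
$$F(\Theta_t(f,u))-F(\Theta_t(f,u_\xi(f)))\to0\quad\text{weakly in }L^2(\mu).\tag{3.16}$$
Take any sequence $t_n\to\infty$ along which both terms converge weakly. By Mazur's lemma, there are convex combinations $G_N$ of the functions $F\circ\Theta_{t_n}$, $n\ge N$, such that $G_N(f,u)$ and $G_N(f,u_\xi(f))$ converge almost everywhere to the respective weak limits. The function $\limsup_NG_N$ is asymptotic. So the two limits agree by (a), and (3.16) follows from weak compactness.

Integrating (3.16) gives (b). The second term in (3.16) is a function of $f$ alone, so applying the operator $I-\mathbf E_\mu[\,\cdot\mid f]$ to (3.16) gives the convergence in (d). It extends to all $F\in L^2(\mu)$ by density. The correlations of $F_1,F_2\in L^2(\mu)$ therefore differ by $o(1)$ from those of $\mathbf E_\mu[F_1\mid f]$ and $\mathbf E_\mu[F_2\mid f]$. This gives the last assertion of (d).

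*Proof of* (c). For bounded Lipschitz $F$, the upper and lower limits of $T^{-1}\int_0^TF\circ\Theta_t\,dt$ are asymptotic functions. By Birkhoff's theorem, both equal the integral of $F$ against the ergodic component of $(f,u)$ for the flow, $\mu$-almost everywhere. By (a), they take this same value at $(f,u_\xi(f))$. Let $F$ range over a countable convergence determining family. If the force is ergodic, then $\mu$ is ergodic by (d), and the limit is $\mu$. □

## 4. The ergodic theorem for some classes of forces

Condition (Q) is preserved when an independent stationary force is added, as one sees by conditioning on that force. We use this observation and the following kernels to produce examples. For an integer $r\ge1$ put
$$\chi_s(t)=\frac1{2\pi}\int e^{i\lambda t-s\lambda^{2r}}\,d\lambda,\qquad\operatorname{Re}s>0.$$

**Lemma 4.1.** *The functions $\chi_1(\cdot-\tau)e$, with $\tau\in\mathbf R$ and $e\in H_0$, belong to $\mathcal D$. Their span is dense in $\mathcal D$ for every $\|\cdot\|_a$.*

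*Proof.* Moving the contour of integration shows that $\chi_s$ and its derivatives decay faster than every exponential, locally uniformly in $s$.

Suppose that a scalar function $b$, with $\int e^{-2a|t|}|b|^2<\infty$, annihilates all translates of $\chi_1$. The function $U(s,\cdot)=b*\chi_s$ is holomorphic in $s$ and satisfies $\partial_sU=(-1)^{r+1}\partial_t^{2r}U$. Since $U(1,\cdot)=0$, all its $s$-derivatives vanish at $s=1$, so $U\equiv0$. Finally, $\chi_s(t)=s^{-1/2r}\chi_1(s^{-1/2r}t)$ and $\int\chi_1=1$. Hence $U(s,\cdot)\to b$ in the sense of distributions as $s\downarrow0$, and $b=0$. □

*(a) Arbitrary stationary forces with a small Gaussian component*

**Theorem 4.1.** *Let $\zeta$ be any stationary force. Let $\eta$ be an independent, centered, mean-square continuous, stationary Gaussian process in $H_0$. Suppose that the absolutely continuous part of the spectral measure of $\eta$ has a matrix density $S(\lambda)$ that is invertible almost everywhere, with*
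$$\int e^{-|\lambda|^p}\,\|S(\lambda)^{-1}\|\,d\lambda<\infty\qquad\text{for some }p>0.\tag{4.1}$$
*Then Theorem 2.1 holds for $f=\zeta+\epsilon\eta$, for every $\epsilon\ne0$ and every $\nu>0$.*

*Proof.* Take $2r\ge p$ and $e\in H_0$. Define $c(\lambda)=e^{-\lambda^{2r}}S(\lambda)^{-1}e$ off a Lebesgue null set carrying the singular part of the spectral measure, and put $c=0$ on that set. By (4.1), $\int c^*Sc\,d\lambda<\infty$. Therefore
$$\int e^{i\lambda t}S(\lambda)c(\lambda)\,d\lambda=2\pi\chi_1(t)e$$
belongs to the Cameron–Martin space of $\eta$. Translations by elements of that space preserve the measure class of the law of $\eta$ ([Bo], Section 2.4). So $\mathcal H$ contains $\chi_1e$ and all its translates, and Lemma 4.1 gives (Q). □

The process $\zeta$ may have jumps, heavy tails with finite variance, and arbitrarily long memory. It may also be periodic or quasi-periodic with a uniform random phase. Condition (4.1) holds for independent components with Ornstein–Uhlenbeck, Matérn or squared exponential covariances. In the last case the sample paths are entire functions of time.

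*(b) Non-Gaussian forces*

**Theorem 4.2.** *Let $\mathsf X$ be a stationary force whose law is quasi-invariant under translation by every element of $C_c^\infty(\mathbf R;H_0)$. Then Theorem 2.1 holds for $f=\mathsf X$ and for $f=\chi_1*\mathsf X$.*

*Proof.* In the first case, $\mathcal H$ contains $C_c^\infty(\mathbf R;H_0)$. In the second, $f$ is a stationary force by Jensen's inequality, and $\mathcal H$ contains $\chi_1*C_c^\infty(\mathbf R;H_0)$. The closure of this set in each norm $\|\cdot\|_a$ contains the functions of Lemma 4.1. So (Q) holds in both cases. □

By Girsanov's theorem, the hypothesis holds for any square integrable stationary diffusion $d\mathsf X=b(\mathsf X)\,dt+dW$ in $H_0$ with Lipschitz drift. It also holds for any continuous stationary force in $H_0$ whose conditional law on each bounded interval, given the rest of the path, is equivalent to that of a Brownian bridge. No bound is needed on how this conditional law depends on the rest of the path.

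*Remarks.*

(i) The proof of (b), taken along integer times, applies to any admissible measure with first marginal $\mathbf P$. So $\mu$ is the only such measure. Admissibility plays the role that adaptedness plays for white noise, and it remains meaningful when the past of the force determines its future.

(ii) Condition (Q) fails for bounded forces and for band-limited forces. The superexponential decay of the shifts is essential to our argument, because it is what allows a shift to act on a whole history in Lemma 3.1.
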